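\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\loc}{loc}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mca}[1]{\mathcal{#1}}
\newcommand{\Nm}{\mathrm{N}}

\title[Finite positive rank over $\bb{Z}_p$-extensions]
{On abelian varieties of finite positive rank over
$\bb{Z}_p$-extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kato and Rohrlich proved that an elliptic curve over $\bb{Q}$ has finite rank over the cyclotomic $\bb{Z}_p$-extension of any abelian field. For a general number field, it has been open whether there is even one abelian variety whose rank over this tower is finite and non-zero. In this paper, by twisting Jacobians of cyclic covers of the line at primes which split in a high layer, we construct such an abelian variety for every $\bb{Z}_p$-extension of every number field, cyclotomic or not. Our result needs no hypothesis on $p$, on $\mu$-invariants, on Tate--Shafarevich groups or on modularity.
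\end{abstract}

\maketitle

\section{Introduction}

The Mordell--Weil theorem says that the points of an abelian variety over each layer of a $\bb{Z}_p$-extension $K_\infty/K$ form a finitely generated group, but it gives no bound for the rank along the tower. Mazur asked in \cite{Ma} whether the group of points over $K_\infty$ is still finitely generated. This is expected for the cyclotomic $\bb{Z}_p$-extension, and it often fails for anticyclotomic ones.

By the work of Kato, Rohrlich and Ribet (\cite{Ka}, \cite{Ro}, \cite{Ri}), the answer is affirmative for elliptic curves over $\bb{Q}$ and cyclotomic $\bb{Z}_p$-extensions of abelian fields. This rests on an Euler system and on non-vanishing of $L$-values, and neither is available over an arbitrary number field. There, even the following problem has, to our knowledge, remained open.
\begin{quote}
{\em Given a $\bb{Z}_p$-extension $K_\infty/K$, is there an abelian variety $A$ over $K$ such that $A(K_\infty)$ is infinite and finitely generated?}
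\end{quote}
Abelian varieties of positive rank which gain no rank in an extension are the input of the definability criterion of Mazur, Rubin and Shlapentokh (\cite{MRS} Theorem 1.1). For quadratic extensions of number fields they were constructed by Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} and, in a slightly different form, by Koymans and Pagano \cite{KP}. Here, we solve the above problem for infinite towers.

Before stating the result, we fix some notation. Let $p$ be any prime number, $K$ a number field, and $K_\infty/K$ a $\bb{Z}_p$-extension. We write $\Gamma:=\Gal(K_\infty/K)$, choose a topological generator $\gamma$ of $\Gamma$, and denote by $K_m$ the layer of degree $p^m$. Our main theorem, in its simplest form, is as follows.

\begin{thm}\label{main}
There exists an abelian variety $A$ over $K$ such that $A(K)$ is infinite and $A(K_\infty)$ is finitely generated. Moreover, $A$ can be chosen so that the $\bb{Z}_p$-corank of $\Sel_{p^\infty}(A/K_m)$ is bounded independently of $m$.
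\end{thm}

\begin{rem}
The variety $A$ is the Weil restriction, from an explicit finite extension of $K$, of the Jacobian of a curve
\[
y^p=n\,\frac{x(x-1)}{(x-a)(x-b)}
\]
of genus $p-1$. See Theorem \ref{precise} for the precise statement. Note that $A(K_\infty)=A(K_m)$ for large $m$, so $A$ is diophantine stable for $K_\infty/K_m$ in the sense of \cite{MRS}.
\end{rem}

In the cyclotomic case, the abelian variety can be defined over $\bb{Q}$.

\begin{cor}\label{overQ}
For every number field $K$ and every prime number $p$, there exists an abelian variety $A$ over $\bb{Q}$ such that $A(\bb{Q})$ is infinite and $A(K(\mu_{p^\infty}))$ is finitely generated.
\end{cor}

Let us explain the difficulties and the idea of the proof. Descent on the above Jacobians leads to Iwasawa modules of $K_\infty/K$ whose $\mu$-invariants are not known to vanish, and can be positive for non-cyclotomic towers. So a descent modulo $p$ over $K_\infty$ does not bound the rank. In addition, the twists on which we can write down a point form a sparse family, and we cannot prescribe all the prime factors of their parameters $n$.

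We use the fact that the rank is bounded as soon as the Selmer group vanishes for {\em one} character $\psi$ of $\Gamma$ of large order $p^k$. For this character, a prime factor of $n$ which does not split completely in $K_{k-1}$ causes only a small error, however many such primes there are. A prime factor which splits completely in $K_k$ behaves like a Kolyvagin prime, and a fixed number of these cancels the $\mu$-invariant. Primes of the second kind are so rare that a simple sieve produces a twist which has a point and involves only the ones we have chosen.

\begin{rem}
We compare our result and method with earlier work.
\begin{itemize}
\item For good ordinary reduction and the cyclotomic tower, the rank is bounded if the Selmer group over $K$ is finite (\cite{Ma}), or if the $p$-part of the Tate--Shafarevich group is finite and the $p$-adic height is non-degenerate (\cite{Sc}). The first condition forces rank zero over $K$. The second can be checked in examples, but is not known to occur with positive rank over every $K$. For passage to finite $p$-extensions when $\mu=0$, see \cite{HM}, and for towers inside a $\bb{Z}_p^2$-extension, see \cite{Li}.
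\item Cutting down a Selmer group by the local conditions at twisting primes is the method of Mazur and Rubin (\cite{MR1}, \cite{MR2}). Primes which split in a high layer are combined with cofactors of a square matrix over the Iwasawa algebra in the Euler system arguments of Kurihara \cite{Ku} and Ohshita \cite{Oh}. Descent on cyclic covers is developed in \cite{PS}. The way we obtain points on twists is classical (cf.\ \cite{GM}).
\item In \cite{ABHS} and \cite{KP}, a point and a Selmer bound are obtained together by controlling every prime factor of the twisting parameter, using additive combinatorics or the circle method. What is new here is that the prime factors are weighted by their splitting in the tower, so that almost all of them can be ignored.
\end{itemize}
We do not prove finite generation for a prescribed abelian variety. Our $A$ depends on $K_\infty/K$, and we do not claim that its rank is already stable from $K$ on.
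\end{rem}

In \S\ref{prelim}, we enlarge $K$ and study two Selmer modules in characteristic $p$. In \S\ref{cheb}, we choose the auxiliary primes and prove the sieve estimate. In \S\ref{covers}, we introduce the Jacobians and reduce the problem to a single character. In \S\ref{descent}, we prove the vanishing of the Selmer group for this character. In \S\ref{final}, we construct the rational point and complete the proofs.

\subsection*{Notation}
The absolute Galois group of a field $F$ is denoted by $G_F$. A prime of $K$ means a finite place, and $\Nm w$ is the absolute norm of $w$. We define the {\em depth} $\delta(w)\in\bb{Z}_{\ge0}\cup\{\infty\}$ of a prime $w$ by requiring that its decomposition group in $\Gamma$ has index $p^{\delta(w)}$. Thus $\delta(w)\ge m$ if and only if $w$ splits completely in $K_m$. Recall that $K_\infty/K$ is unramified outside $p$.

We fix a primitive $p$-th root of unity $\zeta$ and an embedding $\overline{\bb{Q}}\subset\overline{\bb{Q}}_p$. We put $\mca{O}:=\bb{Z}_p[\zeta]$ and $\pi:=\zeta-1$, and identify $\bb{F}_p$ with $\mu_p$ by $i\mapsto\zeta^i$. If $\psi$ is a character with values in a ring $R$, then $R(\psi)$ is the free $R$-module of rank one with action given by $\psi$.

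\section{Preliminaries}\label{prelim}

In this section, we reduce to a convenient base field, and define three constants $r$, $\beta$ and $d$ attached to $K_\infty/K$.

\subsection{}
We first note that $K$ may be enlarged.

\begin{lem}\label{reduction}
Let $K'/K$ be a finite extension. If Theorem \ref{main} holds for $K'K_\infty/K'$, then it holds for $K_\infty/K$.
\end{lem}

\begin{proof}
Let $A'$ be an abelian variety over $K'$ as in the theorem, and $A$ its Weil restriction to $K$. Then $A(K)=A'(K')$. For $m\le\infty$, the $K'$-algebra $K'\otimes_KK_m$ is a product of at most $[K':K]$ copies of $K'K_m$. So $A(K_m)$ is the product of the same number of copies of $A'(K'K_m)$. By Shapiro's lemma, the same holds for Selmer groups.
\end{proof}

Put $K^\flat:=K(\mu_p,\mu_5)$, and let $K'$ be a quadratic extension of $K^\flat$ in which all primes above $p$ split. Since $K'K_\infty/K^\flat$ is abelian, two primes of $K'$ above the same prime of $K^\flat$ have the same depth. We replace $K$ by $K'$. So, until the end of the proof of Theorem \ref{precise}, we assume the following.
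\begin{itemize}
\item[(H1)] $K$ contains $\mu_p$ and $\mu_5$. In particular, $K$ is totally complex, and all its residue fields have at least five elements.
\item[(H2)] The set of primes above $p$ is a disjoint union $\Sigma_1\sqcup\Sigma_2$, and there is a bijection $\Sigma_1\to\Sigma_2$ preserving $[K_v:\bb{Q}_p]$ and $\delta(v)$.
\end{itemize}
We fix an integer $\delta_0\ge0$ such that every prime $v\mid p$ satisfies $\delta(v)\le\delta_0$ or $\delta(v)=\infty$.

\subsection{}
Let $\Omega:=\bb{F}_p[[X]]$, and let $\Psi\colon G_K\to\Gamma\to\Omega^\times$ be the character given by $\gamma\mapsto1+X$. We put
\[
M:=\Omega(\Psi),\qquad M_e:=M/X^eM\quad(e\ge1).
\]
For every prime $w$ we have
\begin{equation}\label{h0}
H^0(K_w,M_e)=M_e[X^{h}],\qquad h=\min\{e,p^{\delta(w)}\}.
\end{equation}
The Cartier dual of $M_e$ is $M_e^*:=(\Omega/X^e)(\Psi^{-1})$, the pairing being the coefficient of $X^{e-1}$ in the product. The automorphism $\iota$ of $\Omega$ defined by $1+X\mapsto(1+X)^{-1}$ induces a semilinear isomorphism $\iota\colon M_e\to M_e^*$ of Galois modules.

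Let $G$ be the Galois group of the maximal extension of $K$ unramified outside $p$. For $i=1,2$, we define
\[
H_i:=\Ker\Big(H^1(G,M)\longrightarrow\bigoplus_{v\in\Sigma_i}H^1(K_v,M)\Big),
\]
and we define $H_{i,e}$ in the same way with $M_e$ in place of $M$. The global and local cohomology groups of $M$ which appear here are finitely generated over the discrete valuation ring $\Omega$.

\begin{lem}\label{control}
The $\Omega$-modules $H_1$ and $H_2$ have the same rank $r$. Fix linearly independent elements $x_{i,1},\dots,x_{i,r}$ of $H_i$. Then there is an integer $\beta\ge0$ such that, for all $e$ and $i$, the module $X^\beta H_{i,e}$ is contained in the span of the images of $x_{i,1},\dots,x_{i,r}$.
\end{lem}

\begin{proof}
Fix $i$, and write $\loc\colon P\to Q$ for the map whose kernel is $H_i$. We have an exact sequence
\[
0\longrightarrow P/X^e\longrightarrow H^1(G,M_e)\longrightarrow H^2(G,M)[X^e]\longrightarrow0,
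\]
and $Q/X^e$ injects into $\bigoplus_{v\in\Sigma_i}H^1(K_v,M_e)$. Let $X^{\beta'}$ annihilate the torsion submodules of $H^2(G,M)$ and $Q/\loc(P)$.

Let $c\in H_{i,e}$. Then $X^{\beta'}c$ is the image of some $y\in P$, and $\loc(y)=X^ez$ for some $z\in Q$. The class of $z$ in $Q/\loc(P)$ is torsion, so $X^{\beta'}z=\loc(y')$ for some $y'\in P$. The element $X^{\beta'}y-X^ey'$ lies in $H_i$ and maps to $X^{2\beta'}c$. Hence $X^{2\beta'}$ annihilates the cokernel of $H_i/X^e\to H_{i,e}$. A maximal independent family spans a submodule of finite colength in $H_i$, so the second assertion will follow from the first.

The number of generators of $H_{i,e}$ is bounded by the exact sequence above, so this cokernel has bounded length. The kernel is a quotient of $(P/H_i)[X^e]$, and also has bounded length. Therefore
\[
\dim_{\bb{F}_p}H_{i,e}=e\cdot\rank_\Omega H_i+O(1).
\]
The dual Selmer group of $H_{1,e}$ is $\iota(H_{2,e})$. Put $h_v:=\min\{e,p^{\delta(v)}\}$. The Greenberg--Wiles formula (\cite{NSW} Theorem 8.7.9), the local Euler characteristic formula and (\ref{h0}) give
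\[
\dim H_{1,e}-\dim H_{2,e}
=-\frac{e[K:\bb{Q}]}{2}-\sum_{v\in\Sigma_1}h_v+\sum_{v\in\Sigma_2}\big(e[K_v:\bb{Q}_p]+h_v\big),
\]
where the first term comes from the complex places. The right hand side is zero by (H2). So the two ranks are equal.
\end{proof}

We allow $r=0$, in which case the determinants below are $1$. We fix cocycles representing the classes $x_{i,j}$, and regard them as functions on $G_K$.

\begin{lem}\label{evaluation}
There exist $g_1,\dots,g_r\in G_{K_\infty}$ such that
\[
\det\big(x_{i,j}(g_l)\big)_{1\le j,l\le r}\ne0
\]
for both $i=1$ and $i=2$.
\end{lem}

\begin{proof}
On $G_{K_\infty}$ the cocycles are homomorphisms, and
\begin{equation}\label{conj}
x_{i,j}(hgh^{-1})=\Psi(h)x_{i,j}(g)\qquad(g\in G_{K_\infty},\ h\in G_K).
\end{equation}
So the image $W$ of $G_{K_\infty}$ in $\Omega^r\oplus\Omega^r$ under all the $x_{i,j}$ is a closed subgroup stable under $1+X$, that is, an $\Omega$-submodule. The kernel of restriction to $G_{K_\infty}$ is $H^1(\Gamma,M)$, which is killed by $X$. Hence $x_{i,1},\dots,x_{i,r}$ stay independent on $G_{K_\infty}$, and both projections of $W$ to $\Omega^r$ have rank $r$.

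For each $i$, choose $w_i\in W^r$ at which the $i$-th determinant is non-zero. The product of the two determinants at $u_1w_1+u_2w_2$ is a non-zero polynomial in $(u_1,u_2)$. It takes a non-zero value on $\Omega^2$, because $\Omega$ is an infinite domain.
\end{proof}

We fix such $g_1,\dots,g_r$, and let $d$ be the larger of the $X$-adic valuations of the two determinants.

\section{Chebotarev density theorem and a sieve}\label{cheb}

In this section, we show that the auxiliary primes can be taken small, and that other primes of large depth can be avoided.

\subsection{}
We use the following two estimates.

\begin{thm}\label{analytic}
There is an absolute constant $c_0$ with the following property. Let $L/K$ be a finite Galois extension of number fields, $C$ a conjugacy class of $\Gal(L/K)$, and $E$ the fixed field of an abelian subgroup which meets $C$. Let $D_E$ be the absolute discriminant of $E$, and $\mca{Q}$ the largest norm of the conductor of a character of $\Gal(L/E)$. Put $\Theta:=2D_E\,\mca{Q}\,[E:\bb{Q}]^{[E:\bb{Q}]}$.
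\begin{itemize}
\item[(i)] {\em (Weiss \cite{We}; see also \cite{TZ1} Theorem 1.1.)} There is a prime of $K$, unramified in $L$, with Frobenius class $C$ and norm at most $\Theta^{c_0}$.
\item[(ii)] {\em (Thorner and Zaman, \cite{TZ2} Theorem 1.1.)} For $x\ge\Theta^{c_0}$, the number of unramified primes with Frobenius class $C$ and norm at most $x$ is at most
\[
c_0\,\frac{\#C}{[L:K]}\cdot\frac{x}{\log x}.
\]
\end{itemize}
\end{thm}

In a $p$-adic field, a unit congruent to $1$ modulo $p^{m+2}$ is a $p^m$-th power. So, for any finite extension $E/K$, the characters of $\Gal(EK_m/E)$ have conductor dividing $p^{m+2}$.

\subsection{}
We now choose the auxiliary primes.

\begin{dfn}
Let $k\ge1$. A family $\mf{q}_1,\dots,\mf{q}_r$ of distinct primes not above $p$ is {\em $k$-admissible} if $\delta(\mf{q}_l)\ge k$ for all $l$, and there are Frobenius elements $\varphi_l\in G_K$ at $\mf{q}_l$ such that
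\[
\ord_X\det\big(x_{i,j}(\varphi_l)\big)_{j,l}\le d\qquad(i=1,2).
\]
\end{dfn}

\begin{prop}\label{aux}
Let $B$ be a finite set of primes containing those above $p$. There is a constant $c_1$ such that, for every $k\ge1$, there exists a $k$-admissible family with $\mf{q}_l\notin B$ and $\Nm\mf{q}_l\le p^{c_1k}$ for all $l$.
\end{prop}

\begin{proof}
Take a finite Galois extension $F/K$ such that all the functions $x_{i,j}$ modulo $X^{d+1}$ factor through $\Gal(F/K)$. Enlarging $F$, we may assume that every prime of $B$ ramifies in $F$. Let $E_l\subset F$ be the fixed field of $g_l$.

The extension $FK_k/E_l$ is the compositum of the cyclic extensions $F/E_l$ and $E_lK_k/E_l$. So it is abelian, and the conductors of its characters divide $p^{k+2}$ times a fixed ideal. By Theorem \ref{analytic} (i), there is a prime $\mf{q}_l$ unramified in $FK_k$, of norm at most $p^{c_1k}$, with a Frobenius element $\varphi_l$ which agrees with $g_l$ on $FK_k$. Here $c_1$ does not depend on $k$. Then $\mf{q}_l\notin B$, $\delta(\mf{q}_l)\ge k$, and $x_{i,j}(\varphi_l)\equiv x_{i,j}(g_l)$ modulo $X^{d+1}$. This gives the condition on determinants.

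If $\mf{q}_l=\mf{q}_{l'}$ with $l\ne l'$, then $g_l$ and $g_{l'}$ are conjugate in $\Gal(F/K)$. By (\ref{conj}), two columns of $(x_{1,j}(g_l))$ are then proportional modulo $X^{d+1}$, which contradicts the definition of $d$.
\end{proof}

\subsection{}
The next proposition controls the remaining prime factors of the twisting parameter.

\begin{prop}\label{sieve}
Let $\mca{A}\subset\mca{O}_K$ be a set of at most four elements, and let $c>0$. The following holds for all sufficiently large $k$. For every non-zero ideal $\mf{m}$ with $\Nm\mf{m}\le p^{ck}$, every residue class modulo $\mf{m}$ contains an element $t\in\mca{O}_K\setminus\mca{A}$ such that each prime $w\nmid\mf{m}$ dividing $\prod_{\alpha\in\mca{A}}(t-\alpha)$ satisfies $\delta(w)\le k-2$.
\end{prop}

\begin{proof}
In this proof, we call $w$ {\em deep} if $\delta(w)\ge k-1$. Implied constants depend only on $K_\infty/K$, $\mca{A}$ and $c$.

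By Theorem \ref{analytic} (ii) for $K_m/K$, and by Chebyshev's bound when $m=0$, there is $c_2\ge1$ such that
\[
\#\{w\mid\Nm w\le x,\ \delta(w)\ge m\}\ll\frac{x}{p^m\log x}\qquad(x\ge\max\{2,p^{c_2m}\}).
\]
Put $\eta:=1/c_2$, and take $m=\min\{k-1,\lfloor\eta\log_px\rfloor\}$. We find that the number of deep primes of norm at most $x$ is $\ll x^{1-\eta}+p^{-k}x/\log x$ for all $x\ge2$. By partial summation,
\begin{equation}\label{recip}
\sum_{w\text{ deep},\ z<\Nm w\le Y}\frac1{\Nm w}\ll z^{-\eta}+p^{-k}\log\log Y\qquad(Y\ge z\ge16).
\end{equation}

Let $z\ge16$ be an integer to be chosen below, and put $Q:=z!\cdot\Nm\mf{m}$. All residue fields have at least five elements. So we can choose $t_0$ in the given class modulo $\mf{m}$ such that $t_0\not\equiv\alpha\pmod w$ for all $\alpha\in\mca{A}$ and all primes $w\mid Q$ with $w\nmid\mf{m}$. Put $D:=[K:\bb{Q}]$, and fix a $\bb{Z}$-basis of $\mca{O}_K$. We may assume that the coordinates of $t_0$ lie in $[0,Q)$.

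Put $H:=\lceil\exp(Q^{D+1})\rceil$, and consider the $H^D$ elements $t=t_0+Qu$, where $u$ has coordinates in $\{1,\dots,H\}$. The norms of all the $t-\alpha$ are bounded by $Y:=c_3(QH)^D$ for a constant $c_3\ge1$. Suppose that $t\notin\mca{A}$ does not have the required property. Then some $t-\alpha$ is divisible by a deep prime $w\nmid Q$, and we have $z<\Nm w\le Y$.

For given $w$ and $\alpha$, the corresponding elements $u$ lie in one residue class modulo $w$. A non-zero element of $w$ has a coordinate of size $\gg(\Nm w)^{1/D}$. So there are $\ll H^D/\Nm w+1$ such $u$. We sum over $w$, using (\ref{recip}) and the bound $\ll Y/\log Y$ for the number of all primes of norm at most $Y$. The proportion of unsuitable $t$ is
\[
\ll z^{-\eta}+p^{-k}\log\log Y+\frac{Y}{H^D\log Y}
\ll z^{-\eta}+p^{-k}(k+\log z!)+\frac1{z!}.
\]
We first choose $z$ large, and then $k$ large. Then this proportion is less than $1$.
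\end{proof}

\section{Cyclic covers of the projective line}\label{covers}

In this section, we define a family of Jacobians, and study their Tate modules and Selmer groups.

\subsection{}
We apply Proposition \ref{sieve} twice with $\mf{m}=p^6\mca{O}_K$, first to $\mca{A}=\{0,1\}$ and then to $\mca{A}=\{0,1,a\}$. We obtain $a,b\in\mca{O}_K$ such that
\[
\Delta:=ab(a-1)(b-1)(a-b)
\]
is non-zero and the following conditions hold.
\begin{itemize}
\item[(C1)] We have $(a,b)\equiv(0,1)$ modulo $p^6$ at each $v\in\Sigma_1$, and $(a,b)\equiv(1,0)$ modulo $p^6$ at each $v\in\Sigma_2$.
\item[(C2)] Every prime $w\nmid p$ dividing $\Delta$ has finite depth.
\end{itemize}
We fix $a$ and $b$ from now on, and put
\[
f(x):=\frac{x(x-1)}{(x-a)(x-b)},\qquad f_1(x):=\frac{x}{x-a},\qquad f_2(x):=\frac{x}{x-b}.
\]

\begin{dfn}
For $n\in K^\times$, let $C_n$ be the smooth projective curve $y^p=nf(x)$. We denote its Jacobian by $J_n$, and the $p$-adic Tate module of $J_n$ by $T_n$.
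\end{dfn}

The curve $C_n$ has genus $p-1$. The automorphism $\sigma\colon y\mapsto\zeta y$ has quotient $\bb{P}^1$, so it defines an action of $\bb{Z}[\zeta]$ on $J_n$, and $T_n$ is free of rank two over $\mca{O}$. The Galois module $J_n(\overline{K})$ is the twist of $J_1(\overline{K})$ by a character $G_K\to\langle\sigma\rangle$ which cuts out $K(n^{1/p})$. At a prime $w\nmid p\Delta$, the four branch points stay distinct, so $C_1$ has good reduction. We deduce the following for such $w$.
\begin{itemize}
\item If $p\mid\ord_w(n)$, then $J_n$ has good reduction at $w$.
\item If $p\nmid\ord_w(n)$, then the inertia group at $w$ acts on the torsion of $J_n$ of order prime to $\Nm w$ through a surjection onto $\langle\sigma\rangle$.
\end{itemize}

Let $P_0\in C_n(K)$ be the point above $x=0$. Using the embedding $P\mapsto[P-P_0]$, we identify $T_n$ with the maximal abelian pro-$p$ quotient of the geometric fundamental group of $C_n$. The divisor of $f_i$ on $C_n$ is divisible by $p$. So adjoining $f_i^{1/p}$ gives an \'etale $\mu_p$-torsor over $C_n$, and hence a $G_K$-invariant homomorphism $\bar\lambda_i\colon T_n\to\bb{F}_p$.

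\begin{lem}\label{residual}
The pair $(\bar\lambda_1,\bar\lambda_2)$ induces an isomorphism $T_n/\pi\simeq\bb{F}_p^2$. In particular, $G_K$ acts trivially on $T_n/\pi$.
\end{lem}

\begin{proof}
Since $\sigma$ fixes $f_i$, the map $\bar\lambda_i$ factors through $T_n/\pi$. Suppose $j_1\bar\lambda_1+j_2\bar\lambda_2=0$. Then $f_1^{j_1}f_2^{j_2}$ is a $p$-th power in $\overline{K}(C_n)$. By Kummer theory, it is equal to some $f^j$ modulo $p$-th powers in $\overline{K}(x)$. The order at $x=1$ shows that $p\mid j$, and the orders at $a$ and $b$ then show that $p\mid j_1$ and $p\mid j_2$. So $\bar\lambda_1$ and $\bar\lambda_2$ are independent.
\end{proof}

\begin{lem}\label{torsion}
Suppose that there are two primes $w\nmid p\Delta$ of different residue characteristics with $p\nmid\ord_w(n)$. Then the torsion subgroup of $J_n(K_\infty)$ is $J_n[\pi]$. Moreover, $[P-P_0]$ has infinite order for every $P\in C_n(K)$ not fixed by $\sigma$.
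\end{lem}

\begin{proof}
The inertia groups at the two primes fix $K_\infty$. So every point of $J_n(K_\infty)$ of prime power order is fixed by $\sigma$. Conversely, $J_n[\pi]\simeq T_n/\pi$ is rational over $K$. If $[P-P_0]$ is torsion, it is fixed by $\sigma$, and so $\sigma P-P$ is a principal divisor. Since the genus is positive, this forces $\sigma P=P$.
\end{proof}

\subsection{}
Here, we study the primes above $p$. Condition (C1) says that the branch points come together in pairs, and that the pairing is different on $\Sigma_1$ and on $\Sigma_2$. Such covers are Mumford curves (cf.\ \cite{vS}). We need only their completely split coverings (cf.\ \cite{Sa}), which we construct directly.

\begin{prop}\label{local}
Let $v\in\Sigma_i$, and suppose that $n$ is a $p$-th power in $K_v$. Then there is a $G_{K_v}$-invariant $\mca{O}$-linear map $\lambda_v\colon T_n\to\mca{O}$ with the following properties.
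\begin{itemize}
\item[(i)] The reduction of $\lambda_v$ modulo $\pi$ is $\pm\bar\lambda_i$.
\item[(ii)] For every finite extension $L/K_v$, the map $H^1(L,T_n)\to H^1(L,\mca{O})$ induced by $\lambda_v$ kills the Kummer image of $J_n(L)$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $n=1$ and, exchanging $a$ and $b$ if necessary, that $i=1$. Write $f=f_1h$, where $h=(x-1)/(x-b)$. On the disc $|x|\ge|p|^3$, which contains $\infty$, we have $|f_1-1|\le|p|^3$. On the disc $|x|\le|p|^3$, we have $|h-1|\le|p|^6$. The binomial series for $(1+u)^{1/p}$ converges for $|u|\le|p|^3$. So $f_1=\tilde f^p$ on the first disc and $h=\tilde h^p$ on the second, where $\tilde f$ and $\tilde h$ are analytic units defined over $K_v$.

Let $U$ and $U'$ be the inverse images of the two discs. They form an affinoid covering of the rigid curve $C_1^{\mathrm{an}}$ over $K_v$. On $U\cap U'$, the function
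\[
\omega:=y/(\tilde f\tilde h)
\]
satisfies $\omega^p=1$. So it is locally constant, and we regard its values as elements of $\mu_p\subset\mca{O}$. Gluing trivial torsors on $U$ and $U'$ by $(\omega-1)/\pi$, we obtain an $\mca{O}/p^m$-torsor for each $m$. By rigid GAGA, these torsors are algebraic. They give compatible classes
\[
\xi_m\in H^1_{\text{\'et}}(C_{1,K_v},\mca{O}/p^m),
\]
and hence a $G_{K_v}$-invariant homomorphism $\lambda_v\colon T_1\to\mca{O}$.

We have $\sigma^*\omega=\zeta\omega$, and so
\[
\sigma^*\Big(\frac{\omega-1}{\pi}\Big)=\zeta\cdot\frac{\omega-1}{\pi}+1.
\]
A constant cocycle is a coboundary. Hence $\sigma^*\xi_m=\zeta\xi_m$, and $\lambda_v$ is $\mca{O}$-linear.

Since $(\zeta^j-1)/\pi\equiv j$ modulo $\pi$, the reduction of $\xi_m$ is the $\mu_p$-torsor with gluing function $\omega$. The torsor defined by $f_1^{1/p}$ is trivialized by $\tilde f$ on $U$ and by $y/\tilde h$ on $U'$, and the ratio of these is $\omega$. This proves (i).

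The class $\xi_m$ is trivial at every point $P\in C_1(L)$, because $P$ lies in $U$ or in $U'$. Pull back the isogeny $p^m\colon J_1\to J_1$ to $C_1$, and push the resulting torsor out along $\lambda_v$. We obtain a torsor which agrees with $\xi_m$ over $\overline{K}_v$ and at $P_0$, so its class is $\xi_m$. Its fiber at $P$ is the image under $\lambda_v$ of the Kummer class of $[P-P_0]$. This proves (ii) for points of this form. Any point of $J_1(L)$ is an integral combination of such points over some finite extension $L'/L$. Since $\Hom(G_L,\mca{O})\to\Hom(G_{L'},\mca{O})$ is injective, (ii) follows.
\end{proof}

\subsection{}
In this subsection, we assume that $n$ is a $p$-th power in $K_v$ for all $v\mid p$. Let $S$ consist of the primes above $p$ and the primes of bad reduction of $J_n$. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$.

\begin{dfn}
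Let $\psi\colon\Gamma\to\overline{\bb{Q}}_p^\times$ be a character of finite order, and $E_\psi$ the field generated over $\bb{Q}_p(\zeta)$ by its values. We put $V_\psi:=T_n\otimes_{\mca{O}}E_\psi(\psi)$ and
\[
\Sel(n,\psi):=\Ker\Big(H^1(G_S,V_\psi)\xrightarrow{\ (\lambda_v)\ }\bigoplus_{v\mid p}H^1(K_v,E_\psi(\psi))\Big).
\]
\end{dfn}

\begin{prop}\label{onechar}
Suppose that $\Sel(n,\psi)=0$ for one character $\psi$ of order greater than $p^{\delta_0}$. Then the $\bb{Z}_p$-corank of $\Sel_{p^\infty}(J_n/K_m)$ is bounded independently of $m$.
\end{prop}

\begin{proof}
Let $G_K$ act on $\Lambda:=\mca{O}[[\Gamma]]$ by the tautological character, and put
\[
\mca{C}:=\mathrm{Cone}\Big(\mathbf{R}\Gamma(G_S,T_n\otimes_{\mca{O}}\Lambda)\xrightarrow{\ (\lambda_v)\ }\bigoplus_{v\mid p}\mathbf{R}\Gamma(K_v,\Lambda)\Big)[-1].
\]
Since $K$ is totally complex, $\mca{C}$ is a perfect complex of $\Lambda$-modules, and its formation commutes with derived base change (\cite{FK} Proposition 1.6.5). For a character $\chi$ of finite order, let $h(\chi)$ be the dimension of $H^1(\mca{C}\otimes^{\mathbf{L}}_{\Lambda,\chi}E_\chi)$. The rank of a matrix over $\Lambda$ cannot increase under specialization, and by the Weierstrass preparation theorem it drops for only finitely many $\chi$. So $h(\chi)\ge\rank_\Lambda H^1(\mca{C})$ for all $\chi$, with equality for all but finitely many.

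We have $H^0(G_S,V_\chi)=0$, because $J_n(K_m)$ has finite torsion for each $m$. If $\chi$ has order greater than $p^{\delta_0}$, then $H^0(K_v,E_\chi(\chi))\ne0$ exactly when $\delta(v)=\infty$. For such $\chi$, we get
\[
h(\chi)=\dim\Sel(n,\chi)+\#\{v\mid p : \delta(v)=\infty\}.
\]
Comparing with $\chi=\psi$, we see that $\Sel(n,\chi)=0$ for all but finitely many $\chi$.

The corank in question is the $\bb{Q}_p$-dimension of
\[
W_m:=\big(\varprojlim_j\Sel_{p^j}(J_n/K_m)\big)\otimes\bb{Q}_p\subset H^1(K_m,T_n\otimes\bb{Q}_p).
\]
Let $\chi$ be a character of $\Gal(K_m/K)$. By inflation and restriction, $(W_m\otimes_{\mca{O}}E_\chi(\chi))^\Gamma$ embeds in $H^1(G_S,V_\chi)$. Its image lies in $\Sel(n,\chi)$ by Proposition \ref{local} (ii), since restriction to a finite extension is injective for coefficients of characteristic zero. Hence $\dim_{\bb{Q}_p}W_m\le(p-1)\sum_\chi\dim\Sel(n,\chi)$, and this is bounded.
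\end{proof}

\section{Descent argument via auxiliary primes}\label{descent}

The goal of this section is the following vanishing theorem. Recall that $\delta_0$, $\beta$ and $d$ were fixed in \S\ref{prelim}, and do not depend on $n$ or $k$.

\begin{thm}\label{vanishing}
Let $k\ge\delta_0+2$ be an integer with $p^{k-1}>p^{k-2}+2d+\beta$. Let $\mf{q}_1,\dots,\mf{q}_r$ be a $k$-admissible family of primes not dividing $p\Delta$. Suppose that $n\in K^\times$ satisfies the following conditions.
\begin{itemize}
\item[(1)] $n$ is a $p$-th power in $K_v$ for all $v\mid p$.
\item[(2)] $\ord_{\mf{q}_l}(n)$ is prime to $p$ for all $l$.
\item[(3)] Every prime of bad reduction of $J_n$ not dividing $p\mf{q}_1\cdots\mf{q}_r$ has depth at most $k-2$.
\end{itemize}
Then $\Sel(n,\psi)=0$ for any character $\psi$ of $\Gamma$ of order $p^k$.
\end{thm}

\subsection{}
We first fix notation and study the auxiliary primes. Put
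\[
R:=\bb{Z}_p[\mu_{p^k}],\qquad\varpi:=\psi(\gamma)-1,\qquad e:=p^{k-1},\qquad s:=p^{k-2}.
\]
Then $\varpi$ is a uniformizer of $R$, and $\pi R=\varpi^eR$. We identify $R/\pi$ with $\Omega/X^e$ by $\varpi\mapsto X$, so that $R(\psi)/\pi=M_e$. Put $\mca{T}:=T_n\otimes_{\mca{O}}R(\psi)$. By Lemma \ref{residual}, the maps $\bar\lambda_1$ and $\bar\lambda_2$ identify $\mca{T}/\pi$ with $M_e\oplus M_e$. For $c\in H^1(G_S,\mca{T})$, we write $\bar c=(c_1,c_2)$ for its image in $H^1(G_S,M_e)^2$.

The decomposition group at $\mf{q}_l$ acts trivially on $R(\psi)$ and on $\mca{T}/\pi$. So the restriction of $\bar c$ to this group is a homomorphism. Let $\tau_l$ be a lift of a generator of its tame inertia group.

\begin{lem}\label{transverse}
Let $c\in H^1(G_S,\mca{T})$ and $j\ge0$. If $X^j\bar c(\tau_l)=0$, then $X^j\bar c$ is locally trivial at $\mf{q}_l$.
\end{lem}

\begin{proof}
Write $\tau=\tau_l$, $\varphi=\varphi_l$ and $N=\Nm\mf{q}_l$. A cocycle representing $c$ vanishes on wild inertia. The tame quotient is generated by $\tau$ and $\varphi$, with $\varphi\tau=\tau^N\varphi$. By condition (2), $\tau$ acts on $\mca{T}$ as a primitive $p$-th root of unity $\zeta'$. Since $N\equiv1$ modulo $p$, we have $c(\tau^N)=c(\tau)$. The cocycle relation now gives
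\[
(\zeta'-1)c(\varphi)=(\varphi-1)c(\tau).
\]
Since $\varphi$ acts trivially on $\mca{T}/\pi$, we can write $\varphi-1=(\zeta'-1)\theta$ for an $R$-linear endomorphism $\theta$ of $\mca{T}$. Then $c(\varphi)=\theta c(\tau)$, and the lemma follows by reduction modulo $\pi$.
\end{proof}

\subsection{}
We can now carry out the descent.

\begin{proof}[Proof of Theorem \ref{vanishing}]
Suppose that $\Sel(n,\psi)\ne0$. Then there is $c\in H^1(G_S,\mca{T})$ which maps into $\Sel(n,\psi)$ and is not divisible by $\varpi$ modulo torsion. Since $H^1(G_S,\mca{T})/\pi$ injects into $H^1(G_S,\mca{T}/\pi)$, we have
\begin{equation}\label{primitive}
X^{e-1}\bar c\ne0.
\end{equation}
We derive a contradiction in four steps.

{\em The first step.} We show that $X^sc_i$ is locally trivial at every $v\in\Sigma_i$. The class $\lambda_v(c)\in H^1(K_v,R(\psi))$ is torsion. If $\delta(v)=\infty$, this group is $\Hom(G_{K_v},R)$, which has no torsion. Otherwise $\delta(v)\le k-2$. The torsion subgroup is then a quotient of $H^0(K_v,(E_\psi/R)(\psi))$, so it is killed by $\psi(\gamma)^{p^{\delta(v)}}-1$. This element has $\varpi$-adic valuation $p^{\delta(v)}\le s$. In both cases $\varpi^s\lambda_v(c)=0$, and the claim follows from Proposition \ref{local} (i).

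{\em The second step.} We show that $X^sc_i$ is unramified outside $p\mf{q}_1\cdots\mf{q}_r$. Let $w$ be any other prime in $S$, and $I_w$ its inertia group. Since $\mu_p\subset K$, Frobenius acts trivially on the quotient of order $p$ of $I_w$. So the restriction of $c_i$ to $I_w$ is a homomorphism with values in $H^0(K_w,M_e)$. This module is killed by $X^s$, by (\ref{h0}) and condition (3). Note that the number of such primes $w$ plays no role.

{\em The third step.} We show that $X^{s+d}\bar c$ is locally trivial at every $\mf{q}_l$. Fix $i$, and put $i':=3-i$. For $1\le j\le r$, the class $\iota(x_{i',j})\in H^1(G,M_e^*)$ is unramified outside $p$ and locally trivial on $\Sigma_{i'}$. Consider
\[
X^sc_i\cup\iota(x_{i',j})\in H^2(K,\mu_p)\otimes_{\bb{F}_p}\Omega/X^e.
\]
By the first two steps, its local invariants vanish away from the $\mf{q}_l$. At $\mf{q}_l$, both classes are homomorphisms and the second is unramified. By local duality, the invariant there is
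\[
u_l\cdot X^sc_i(\tau_l)\cdot\iota\big(x_{i',j}(\varphi_l)\big),
\]
where $u_l\in\bb{F}_p^\times$ does not depend on $j$. The sum of the invariants is zero, so
\[
\sum_{l=1}^r\iota\big(x_{i',j}(\varphi_l)\big)\,u_lX^sc_i(\tau_l)=0\qquad(1\le j\le r).
\]
The determinant of the matrix $(\iota(x_{i',j}(\varphi_l)))$ has valuation at most $d$. Multiplying by its matrix of cofactors, we obtain $X^{s+d}c_i(\tau_l)=0$ for all $l$. This holds for both $i$, so Lemma \ref{transverse} gives the claim.

{\em The fourth step.} By the previous steps, $X^{s+d}c_i$ is unramified outside $p$ and locally trivial on $\Sigma_i$. So it belongs to $H_{i,e}$. By Lemma \ref{control}, we can write
\[
X^{s+d+\beta}c_i=\sum_{j=1}^r\nu_jx_{i,j},\qquad\nu_j\in\Omega/X^e.
\]
The left hand side vanishes at each $\varphi_l$ by the third step. Using cofactors again, we get $X^d\nu_j=0$ for all $j$. Hence $X^{s+2d+\beta}c_i=0$ for $i=1,2$. Since $s+2d+\beta\le e-1$, this contradicts (\ref{primitive}).
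\end{proof}

\section{Twists with a rational point}\label{final}

In this section, we prove the precise form of our main theorem, and deduce the results stated in the introduction.

\begin{thm}\label{precise}
Assume {\em (H1)} and {\em (H2)}, and let $a$ and $b$ be as in \S\ref{covers}. Then there are infinitely many classes $n\in K^\times/K^{\times p}$ with the following properties.
\begin{itemize}
\item[(i)] $J_n(K)$ is infinite.
\item[(ii)] The $\bb{Z}_p$-corank of $\Sel_{p^\infty}(J_n/K_m)$ is bounded independently of $m$.
\item[(iii)] $J_n(K_\infty)$ is finitely generated, with torsion subgroup $(\bb{Z}/p\bb{Z})^2$.
\end{itemize}
\end{thm}

\begin{proof}
Choose primes $\mf{l}_1,\mf{l}_2\nmid p\Delta$ of depth $0$ and of different residue characteristics. Let $B$ be the set of primes dividing $p\Delta\mf{l}_1\mf{l}_2$. For each $k$, Proposition \ref{aux} gives a $k$-admissible family $\mf{q}_1,\dots,\mf{q}_r$ outside $B$ such that
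\[
\mf{m}:=p^4(\mf{l}_1\mf{l}_2\mf{q}_1\cdots\mf{q}_r)^2
\]
has norm at most $p^{ck}$, with $c$ independent of $k$. We take $k$ so large that Proposition \ref{sieve} applies to this $c$ and to $\mca{A}=\{0,1,a,b\}$, and that the inequalities in Theorem \ref{vanishing} hold. By (C2), we may also assume that all primes of $B$ not above $p$ have depth at most $k-2$.

By Proposition \ref{sieve}, there is $t\in\mca{O}_K\setminus\mca{A}$ satisfying the following conditions.
\begin{itemize}
\item $t\equiv p^3$ modulo $p^4$.
\item $\ord_w(t)=1$ for $w=\mf{l}_1,\mf{l}_2,\mf{q}_1,\dots,\mf{q}_r$.
\item Every prime $w\nmid\mf{m}$ dividing $t(t-1)(t-a)(t-b)$ has depth at most $k-2$.
\end{itemize}
Put $n:=f(t)^{-1}$. By the first condition and (C1), we have $f(t)\equiv1$ modulo $p^3$ at every $v\mid p$. So $n$ is a $p$-th power in $K_v$. At each prime $w$ in the second condition, $t-1$, $t-a$ and $t-b$ are units, so $\ord_w(n)=-1$. A prime of bad reduction of $J_n$ divides $p\Delta\,t(t-1)(t-a)(t-b)$. So, unless it divides $p\mf{q}_1\cdots\mf{q}_r$, it has depth at most $k-2$.

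Thus Theorem \ref{vanishing} applies, and Proposition \ref{onechar} gives (ii). The point $P=(t,1)$ lies in $C_n(K)$ and is not fixed by $\sigma$. Lemma \ref{torsion}, applied with $\mf{l}_1$ and $\mf{l}_2$, gives (i) and the assertion on torsion in (iii).

By (ii), the rank of $J_n(K_m)$ is bounded. Choose $m$ such that $J_n(K_\infty)/J_n(K_m)$ is a torsion group. For $Q\in J_n(K_\infty)$ and $g\in\Gal(K_\infty/K_m)$, the point $gQ-Q$ is torsion, so it is killed by $p$. Hence multiplication by $p$ maps $J_n(K_\infty)$ into $J_n(K_m)$, with finite kernel. This proves (iii).

Finally, there are infinitely many choices for $\mf{l}_1$, and $\ord_{\mf{l}_1}(n)=-1$. So we obtain infinitely many classes $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduction} and the discussion after it, we may assume (H1) and (H2). Then we can take $A=J_n$ as in Theorem \ref{precise}.
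\end{proof}

\begin{proof}[Proof of Corollary \ref{overQ}]
Enlarging $K$, we may assume that $K$ is Galois over $\bb{Q}$ and contains $\mu_{2p}$. Then $K_\infty:=K(\mu_{p^\infty})$ is a $\bb{Z}_p$-extension of $K$, and is Galois over $\bb{Q}$. Let $A'$ be an abelian variety over $K$ given by Theorem \ref{main}, and $A$ its Weil restriction to $\bb{Q}$. Then $A(\bb{Q})=A'(K)$ is infinite. The group $A(K_\infty)$ is the product of the groups of $K_\infty$-points of the conjugates of $A'$. Every automorphism of $K$ extends to $K_\infty$, so each factor is isomorphic to $A'(K_\infty)$. Hence $A(K_\infty)$ is finitely generated.
\end{proof}

\end{document}
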